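\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
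\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\CH}{CH}

\title{Intertwining operators and embeddings\\ for principal series of quasi-split real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the dimension of the space of intertwining operators between any two principal series of a quasi-split real reductive group, in terms of the Chow group of an explicit variety built from the dual group.
We also decide when two representations induced from generic representations admit a nonzero intertwining operator.
In particular we find all embeddings of a generic representation into principal series.
\end{abstract}

\section{Introduction}
Let $G$ be the group of real points of a connected reductive quasi-split group and $B=TN$ a Borel subgroup.
For a character $\chi$ of $T$, let $I(\chi)$ be the normalized principal series.
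Every irreducible Harish-Chandra module $V$ embeds in some $I(\chi)$, and the maps $V\to I(\chi)$ are governed by the Jacquet module $J(V)$ of Casselman~\cite{Ca}:
\begin{equation}\label{eq:Frob}
\Hom(V,I(\chi))=\Hom_T\bigl(J(V)/\fn J(V),\chi e^\rho\bigr).
\end{equation}
The problem is to say which $\chi$ occur, and how often.
When $V$ is itself a principal series, this is the problem of intertwining numbers, which goes back to Bruhat~\cite{Br}.
Abe~\cite{Ab1} described $J(V)$ for the principal series generated by the trivial $K$-type, where only one Weyl group orbit of characters occurs.
In general there are also differential operators and mixtures of differential and integral operators.

In this paper we solve the problem when $V$ is an arbitrary principal series or an irreducible generic representation.
We make no assumption on the infinitesimal character.

The answer uses the parameter space of Adams, Barbasch and Vogan~\cite{ABV}.
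Let ${}^LG=G^\vee\rtimes\Gamma$ with $\Gamma=\mathrm{Gal}(\C/\R)$.
For a semisimple $\lambda\in\fg^\vee$, let $\fg(\lambda)$, $\fp(\lambda)$ and $\fn(\lambda)$ be the sums of the eigenspaces of $\ad\lambda$ with eigenvalues in $\Z$, $\Z_{\ge0}$ and $\Z_{>0}$.
Put $[\lambda]=\lambda+\fn(\lambda)$ and
\[
\cX=\{(y,[\lambda])\mid y\in{}^LG\setminus G^\vee,\ y^2=\exp(2\pi i\lambda)\}.
\]
A Langlands parameter $\phi$ gives a pair $(y,\lambda)$ by $\phi(z)=z^\lambda\bar z^{\Ad(y)\lambda}$ and $y=\exp(\pi i\lambda)\phi(j)$.
This identifies the classes of Langlands parameters with the $G^\vee$-orbits on $\cX$ \cite[Chapter~6]{ABV}.
Thus every irreducible representation has an orbit.

Let $P=LN_P$ be a standard parabolic subgroup, and $\sigma$ an irreducible representation of $L$ with parameter $(y,\lambda)$ in ${}^LL$.
Let $U^+$ and $U^-$ be the centralizers of $y^2$ in $N_P^\vee$ and in the opposite unipotent group.
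We attach to $\sigma$ two affine spaces
\[
C^\pm(\sigma)=\{(y,[\Ad(u)\lambda])\mid u\in U^\pm\}\subset\cX.
\]
For characters $\chi,\chi'$ of $T$ set
\[
Z(\chi,\chi')=\{(g,x)\in G^\vee\times C^+(\chi)\mid gx\in C^-(\chi')\}.
\]
The group $A^\vee=(T^\vee)^\Gamma$ acts on this variety by left multiplication on $g$.
We write $\CH$ for the Chow group of cycles of all dimensions, with complex coefficients.

\begin{thm}[Section~\ref{sec:numbers}]\label{thm:A}
For all characters $\chi,\chi'$ of $T$,
\[
\dim\Hom(I(\chi),I(\chi'))=\dim\CH(Z(\chi,\chi'))^{A^\vee}.
\]
\end{thm}

If $G$ is split or complex, then $A^\vee$ is connected and acts trivially on the Chow group.
The right-hand side is nonzero exactly when $Z(\chi,\chi')$ is nonempty, and this can be decided with roots.
Let $W$ be the little Weyl group and $R^+$ the set of positive absolute roots.
For $w\in W$, list $wR^+\cap R^+=\{\beta_1,\dots,\beta_m\}$ in the order in which a minimal gallery from $wR^+$ to $-R^+$ crosses their walls.

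\begin{cor}\label{cor:chain}
We have $\Hom(I(\chi),I(\chi'))\ne0$ if and only if there exist $w\in W$, indices $i_1<\dots<i_k$ $(k\ge0)$ and characters $w\chi=\chi_0,\chi_1,\dots,\chi_k=\chi'$ such that
\[
n_j=-\langle d\chi_{j-1},\beta_{i_j}^\vee\rangle\in\Z_{>0},\qquad \chi_j=\chi_{j-1}\,e^{n_j\beta_{i_j}}\qquad(1\le j\le k).
\]
\end{cor}

The existence criterion extends to all parabolic subgroups.
Fix a nondegenerate unitary character $\eta$ of $N$.
Call a module \emph{generic} if its Casselman--Wallach globalization has a nonzero $\eta$-Whittaker functional.
Every $I(\chi)$ is generic.
Let $\Delta(\sigma)$ and $\nabla(\sigma)$ be the standard modules with Langlands quotient and Langlands submodule $\sigma$.
Both equal $\sigma$ if $\sigma$ is tempered or has a Whittaker model.

\begin{thm}[Section~\ref{sec:singular}]\label{thm:B}
Let $\sigma,\sigma'$ be irreducible representations of the Levi factors of standard parabolic subgroups $P,P'$.
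Set $V=\Ind_P^G\Delta(\sigma)$ and $V'=\Ind_{P'}^G\nabla(\sigma')$.
\begin{enumerate}
\item If no orbit meets both $C^+(\sigma)$ and $C^-(\sigma')$, then $\Ext^k(V,V')=0$ for all $k$.
\item If some orbit meets both, and $V$ and $V'$ are generic, then $\Hom(V,V')\ne0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:embed}
Let $V$ and $\sigma$ be irreducible representations of $G$ and $L$.
\begin{enumerate}
\item If $V$ embeds in $\Ind_P^G\sigma$, then the orbit of $V$ meets $C^-(\sigma)$.
\item If $V$ and $\Ind_P^G\sigma$ are generic, the converse holds, and the embedding is unique up to a scalar.
\item If $\Ind_P^G\sigma$ is generic, its generic composition factor is a submodule if and only if
$(\fg^\vee)^y+\Ad(u)\fp(\lambda)=\fg(\lambda)$ for some $u\in U^-$.
\end{enumerate}
\end{cor}

For a nongeneric irreducible $V$ we obtain only the necessary condition (1).

For complex groups, Abe~\cite{Ab2} determined when two principal series admit a nonzero homomorphism,and Stroppel~\cite{St} showed that the dimension can exceed one.
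To our knowledge the dimension formula is new even for these groups.
For real groups, the Bruhat filtration of a Jacquet module is described in \cite{Ab3}.
The embedding problem is solved in real rank one~\cite{Co}.
In higher rank one has the embeddings given by leading exponents~\cite{Mi}, the results on discrete series in \cite{MO,Ya}, and the injectivity theorem for standard modules \cite{V1,CS}.
The last result concerns dominant inducing data, while Corollary~\ref{cor:embed} treats data in any position.

Here are three examples.
For $G=SL(2,\R)$, the variety $Z(e^{-\rho},e^{\rho})$ is the disjoint union of $\C^\times\times\C^\times$ and $\C^\times\times\C$.
The corresponding two-dimensional space is spanned by $d/dt$ and $|d/dt|$ on the circle.

Next let $G=GL(3,\C)$, $\chi=|z_3/z_2|^2$ and $\chi'=|z_1/z_2|^2$.
Up to open conditions, a point of $Z(\chi,\chi')$ consists of $g\in GL(3,\C)$ and two flags in $\C^3$ whose planes contain $e_1$ and $g^{-1}e_3$.
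Either these two vectors are proportional or the two planes coincide.
So there are two irreducible components, and two independent intertwining operators.

Finally let $G=GL(n,\R)$.
A point of $\cX$ with $y^2=1$ is an involution $y$ and a decreasing $\Z$-filtration on $\C^n$.
The character $t^a\operatorname{sgn}(t)^\varepsilon$ corresponds to a line with $y=(-1)^\varepsilon$ and jump $a$.
A generic irreducible $V$ with such a parameter embeds in $I(\chi_1,\dots,\chi_n)$ exactly when there is a $y$-stable flag $\C^n=E_1\supset\dots\supset E_{n+1}=0$ for which $E_i/E_{i+1}$ corresponds to $\chi_i$.

Section~\ref{sec:fund} collects the known results that we use.
In Section~\ref{sec:filt} we construct filtrations which match wall-crossing functors with projective lines in $\cX$.
We prove Theorem~\ref{thm:B} for a regular infinitesimal character in Section~\ref{sec:regular}, and in general in Section~\ref{sec:singular}.
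In Section~\ref{sec:numbers} we identify weight spaces of Jacquet modules with homology groups and deduce Theorem~\ref{thm:A}.
The idea of comparing both with the same bimodule is due to Soergel~\cite{So}.
Bezrukavnikov and Vilonen~\cite{BV} used it to prove Koszul duality for quasi-split real groups.
Section~\ref{sec:numbers} is close to their work in spirit, but does not use their theorem.

\subsection*{Notations}
Lie algebras are complexified, and $\theta$ is a Cartan involution.
Modules are $(\fg,K)$-modules of finite length, $\Hom$ and $\Ext$ are those of $(\fg,K)$-modules, and induction is normalized.
For a Cartan subalgebra $\fh$ we identify $\fh^*$ with the Lie algebra of the dual torus, so that coroots are roots of $G^\vee$.
We write $X^*$ for the lattice of algebraic characters and $e^\mu$ for the character given by $\mu\in X^*$.

For a regular $\lambda\in\fh^*$, a root $\alpha$ is \emph{positive integral} if $\langle\lambda,\alpha^\vee\rangle\in\Z_{>0}$.
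The words simple and chamber refer to this positive system, and $W(\lambda)$ is its Weyl group.

A \emph{filtration with pieces} $\cF_1,\dots,\cF_r$ of an object $\cF$ of a derived category is a sequence of morphisms $0=F_0\to F_1\to\dots\to F_r=\cF$ with cones $\cF_1,\dots,\cF_r$.
The order of the pieces will matter.

\section{Standard modules and fundamental properties}\label{sec:fund}
An induced torus is a product of copies of $\mathbb{G}_m$ and $\mathrm{Res}_{\C/\R}\mathbb{G}_m$.
The $\Gamma$-fixed subgroup of its dual is connected.

\begin{lem}\label{lem:red1}
In Theorems~\ref{thm:A} and \ref{thm:B} we may assume that the derived group of $G$ is simply connected.
\end{lem}
\begin{proof}
Take a central extension $\widetilde G\to G$ by an induced torus $D$, with simply connected derived group.
It is surjective on real points.
Pulling back preserves $\Hom$, and by the Hochschild--Serre spectral sequence it does not affect the vanishing of all $\Ext^k$.

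We have $\widetilde G^\vee/G^\vee=D^\vee$.
Choose a $\Gamma$-fixed central torus $D_1\subset\widetilde G^\vee$ which maps isogenously onto $(D^\vee)^\Gamma$.
If $g\in\widetilde G^\vee$ conjugates an element of ${}^LG\setminus G^\vee$ to another one, its image in $D^\vee$ is $\Gamma$-fixed, so $g\in D_1G^\vee$.
Hence the condition on orbits is the same for both groups.
Moreover $Z(\chi,\chi')$ is replaced by $(D_1\times Z(\chi,\chi'))/(D_1\cap G^\vee)$ and $A^\vee$ by $D_1A^\vee$.
This does not change the invariants in the Chow group.
\end{proof}

We make this assumption from now on, and fix a regular $\lambda$.
If $\lambda_0\in\lambda+X^*$ lies in the closed chamber of $\lambda$, let $W_0\subset W(\lambda)$ be its stabilizer.
Let $\psi$ be the translation functor from $\lambda$ to $\lambda_0$, and $\psi^*$ its two-sided adjoint.
For a simple reflection $s$ we can choose $\lambda_0$ with $W_0=\{1,s\}$.
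We then write $\psi_s$ for $\psi$ and put $\Theta_s=\psi_s^*\psi_s$.
The adjunction maps define complexes of functors
\[
\Sigma_s=(\mathrm{id}\to\Theta_s),\qquad\Sigma_s^*=(\Theta_s\to\mathrm{id}),
\]
with $\Theta_s$ in degree $0$.
They act on the bounded derived category of modules with generalized infinitesimal character $\lambda$, and $\Sigma_s$ is left adjoint to $\Sigma_s^*$.
If $\psi_s\cF=0$, then $\Sigma_s^*\cF=\cF[-1]$.

\begin{lem}\label{lem:BG}
Let $V,V',V_0$ be modules on which the center $Z(\fg)$ of $U(\fg)$ acts by scalars.
\begin{enumerate}
\item The composition $V\to\Theta_sV\to V$ is zero.
\item $\psi^*\psi V$ has a filtration with one piece $\Sigma_{s_k}\cdots\Sigma_{s_1}V$ for each element of $W_0$, where $s_1\cdots s_k$ is a reduced expression of that element.
\item Let $0\to V'\to\psi_s^*V_0\to V\to0$ be exact.
If $\psi_sV\simeq V_0$, the surjection is isomorphic to the adjunction map, so $\Sigma_s^*V\simeq V'$; for this no condition on $V'$ is needed.
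If $\psi_sV'\simeq V_0$, the injection is isomorphic to the adjunction map, so $\Sigma_sV'\simeq V$.
\end{enumerate}
\end{lem}
\begin{proof}
On modules with a fixed infinitesimal character, natural transformations between projective functors are the same as homomorphisms between their values on the dominant Verma module \cite[Theorem~3.5]{BG}.
These values are projective in category $\mathcal O$.
So (1) and (2) may be checked on the dominant Verma module, in the derived category of $\mathcal O$.
There (1) holds because $\Theta_s$ gives a nonsplit extension of two Verma modules, and (2) is the usual Verma flag.

For (3), let $\iota\colon V_0\to\psi_s\psi_s^*V_0$ be the unit.
The image under $\psi_s^*$ of the dominant Verma module has endomorphism ring $\C[z]/(z^2)$, where $z\in Z(\fg)$ vanishes at $\lambda$ \cite{So}.
By the same principle, $(\iota,\psi_s(z)\iota)\colon V_0\oplus V_0\to\psi_s\psi_s^*V_0$ is an isomorphism.
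The surjection $f\colon\psi_s^*V_0\to V$ satisfies $fz=0$.
Hence its adjoint $\psi_s(f)\iota\colon V_0\to\psi_sV$ is surjective, and it is bijective by comparing lengths.
The second assertion follows by taking contragredients.
\end{proof}

Let $\cX_\lambda\subset\cX$ be the part with infinitesimal character $\lambda$.
For fixed $y$, the group with Lie algebra $\fg(\lambda)$ moves $[\lambda]$ over a copy of its flag variety.
Thus each $x\in\cX_\lambda$ lies on a projective line $\ell_s(x)$ for each simple reflection $s$.
For $\cS\subset\cX_\lambda$ put
\[
s\cdot\cS=\bigcup_{x\in\cS}\bigl(\ell_s(x)\setminus\{x\}\bigr).
\]
This operation commutes with $G^\vee$, and $s\cdot\cS$ meets $\cS'$ if and only if $\cS$ meets $s\cdot\cS'$.

A \emph{datum} $\gamma=(M,\delta)$ consists of a Levi subgroup $M$ and an essentially square-integrable irreducible representation $\delta$ of $M$, whose Harish-Chandra parameter $\lambda_\gamma$ is conjugate to $\lambda$.
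For a parabolic subgroup $P$ with Levi factor $M$ put $I(P,\gamma)=\Ind_P^G\delta$, and let $C^\pm(P,\gamma)$ be the corresponding affine spaces.
The module $I(P,\gamma)$ is the standard module $\Delta(\gamma)$ if $\re(\lambda_\gamma-\theta\lambda_\gamma)$ is dominant for $P$.
It is $\nabla(\gamma)$ if this weight is antidominant.
Its composition factors do not depend on $P$, and we call $\gamma$ generic if it is generic.

A simple reflection $s$ determines a simple integral root $\alpha=\alpha_s(\gamma)$ for $\lambda_\gamma$.
If $\alpha$ is not imaginary, that is, not a root of $M$, then $s\times\gamma$ denotes the datum obtained by translating $\delta$ from $\lambda_\gamma$ to $s_\alpha\lambda_\gamma$.
We use the following known facts.

\medskip\noindent
(F1) \emph{Orthogonality.}
If $\gamma$ and $\gamma'$ are not conjugate, then $\Ext^k(\Delta(\gamma),\nabla(\gamma'))=0$ for all $k$.
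This holds because the two modules localize to the $!$- and $*$-extensions of distinct irreducible equivariant connections on orbits in the flag variety \cite{HMSW,BL}.

\medskip\noindent
(F2) \emph{Translation.}
Translation within the open chamber is an equivalence which commutes with $\Sigma_s$ and $\Sigma_s^*$.
It takes $I(P,\gamma)$, $\Delta(\gamma)$ and $\nabla(\gamma)$ to the same modules for the translated datum (\cite{SV}, \cite[Chapters~7, 8]{V2}).

\medskip\noindent
(F3) \emph{Cayley transforms} (\cite{SV}, \cite[Chapters~7, 8]{V2}).
Let $\alpha=\alpha_s(\gamma)$ be real, and let $L\supset M$ be the centralizer of the kernel of $\alpha$ in the split center of $M$.
If $\alpha$ fails the parity condition, the standard modules of $L$ for $\gamma$ and $s\times\gamma$ are irreducible.
Otherwise $\gamma$ and $s\times\gamma$ have the same inverse Cayley transforms, which are one or two data $(L,\delta_i)$.
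There are exact sequences
\[
0\to{\textstyle\bigoplus_i}\delta_i\to\Delta_L(\gamma)\to F(\gamma)\to0,\qquad
0\to F(\gamma)\to\nabla_L(\gamma)\to{\textstyle\bigoplus_i}\delta_i\to0,
\]
where $F(\gamma)$ is irreducible and $\psi_sF(\gamma)=0$.

If $\alpha_s(\gamma)$ is compact imaginary, then $\psi_s\delta=0$.
If it is noncompact imaginary, then $\gamma$ is an inverse Cayley transform of its Cayley transforms $\gamma'$ and $s\times\gamma'$, which may be conjugate.
In this case $\Theta_s\delta$ has socle and cosocle $\delta$.
Its other composition factors are the modules $F$ of the distinct Cayley transforms.

\medskip\noindent
(F4) \emph{Langlands parameters} (\cite{V3}, \cite[Chapters~12, 13]{ABV}, \cite{AdC}).
The parameter of $\delta$ is a pair $(y,\lambda_\gamma)$ in ${}^LM$, where $y$ normalizes the dual torus and acts on $\fh^*$ by $-\theta$.
We put $x(\gamma)=(y,[\lambda_\gamma])$.
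A nonzero translate of $\delta$ by $\mu\in X^*$ within the closed chamber for $M$ has parameter $(y,\lambda_\gamma+\mu)$.
A real root $\alpha=\alpha_s(\gamma)$ satisfies the parity condition if and only if $y$ acts by $-1$ on the root space of $\alpha^\vee$.
In that case a general point of $\ell_s(x(\gamma))$ lies in the orbit of the inverse Cayley transforms.

\medskip\noindent
(F5) \emph{Whittaker functionals} \cite{Ko,V1,CHM}.
The functor $\V$ of $(\fn,\eta)$-coinvariants of the Casselman--Wallach globalization is exact.
For irreducible $\sigma$ we have $\dim\V\Ind_P^G\sigma\le1$, and equality implies that $\sigma$ has a Whittaker model.
Each $L$-packet has exactly one member whose standard module is generic.
An irreducible module with infinitesimal character $\lambda$ is generic for some $\eta$ if and only if no $\psi_s$ kills it.

Let $S=\C[[\fh^*]]$ be the completion of $Z(\fg)$ at $\lambda$.
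Whittaker reduction is a monoidal functor from Harish-Chandra bimodules to $Z(\fg)$-bimodules \cite{Ko,BF}.
It gives isomorphisms
\begin{equation}\label{eq:V}
\V\psi\simeq\V,\qquad\V\psi^*\simeq S\otimes_{S^{W_0}}\V,
\end{equation}
and takes adjunction maps to adjunction maps.

\section{Construction of filtrations}\label{sec:filt}
We first recall how translation interacts with induction.
If $E$ is a finite-dimensional representation, then $(\Ind_P^G\sigma)\otimes E=\Ind_P^G(\sigma\otimes E)$.
This module is filtered by the $P$-submodules of $E$, with the higher weights coming first.
For the representation $E$ which defines $\psi$, only the extreme weight $\lambda_0-\lambda$ contributes to the translation.
For $\psi^*$, only the $W_0$-conjugates of $\lambda-\lambda_0$ contribute \cite[Lemma~7.2.18]{V2}.
Hence $\psi$ commutes with induction, and so does $\psi_s^*$ when the root of $s$ belongs to the Levi factor.

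\begin{lem}\label{lem:step}
Let $\alpha=\alpha_s(\gamma)$, and assume that $-\alpha$ is a root of $N_P$.
There is an exact sequence
\[
0\to I(P,s\times\gamma)\to\psi_s^*V_0\to I(P,\gamma)\to0,\qquad V_0\simeq\psi_sI(P,\gamma)\simeq\psi_sI(P,s\times\gamma).
\]
The datum $\gamma$ is generic if and only if $s\times\gamma$ is, and
\begin{align*}
I(P,s\times\gamma)&\simeq\Sigma_s^*I(P,\gamma),& C^-(P,s\times\gamma)&=s\cdot C^-(P,\gamma),\\
I(P,\gamma)&\simeq\Sigma_sI(P,s\times\gamma),& C^+(P,\gamma)&=s\cdot C^+(P,s\times\gamma).
\end{align*}
\end{lem}
\begin{proof}
The sequence is the filtration just described, since $s_\alpha\lambda_\gamma$ is higher than $\lambda_\gamma$ with respect to $P$.
Lemma~\ref{lem:BG} (3) and \eqref{eq:V} give the assertions on modules.

By (F4), $x(s\times\gamma)=(y,[s_\alpha\lambda_\gamma])$.
The root subgroup of $\alpha^\vee$ lies in $U^-$, and it moves this point over $\ell_s(x(\gamma))\setminus\{x(\gamma)\}$.
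Applying $U^-$ gives the formula for $C^-$.
The formula for $C^+$ follows in the same way from the root subgroup of $-\alpha^\vee$.
\end{proof}

\begin{prop}\label{prop:word}
For any $(P,\gamma)$ there are data $\gamma^+,\gamma^-$ and simple reflections $s_i,t_i$ such that
\begin{align*}
I(P,\gamma)&\simeq\Sigma_{s_k}\cdots\Sigma_{s_1}\Delta(\gamma^+),& C^+(P,\gamma)&=s_k\cdots s_1\cdot\{x(\gamma^+)\},\\
I(P,\gamma)&\simeq\Sigma^*_{t_l}\cdots\Sigma^*_{t_1}\nabla(\gamma^-),& C^-(P,\gamma)&=t_l\cdots t_1\cdot\{x(\gamma^-)\}.
\end{align*}
The integral roots in $N_P$ are all positive for $\gamma^+$ and all negative for $\gamma^-$.
If $\gamma$ is generic, so are $\gamma^\pm$.
\end{prop}
\begin{proof}
If some $\alpha_s(\gamma)$ is a root of $N_P$, pass to $s\times\gamma$ and use Lemma~\ref{lem:step}.
This lowers the number of positive integral roots in $N_P$ by one.
We arrive at a datum $\gamma^-$ for which no simple integral root, and hence no positive integral root, lies in $N_P$.
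Then $C^-(P,\gamma^-)$ is a point.
Subtracting a large multiple of the sum of the roots of $N_P$ keeps $\lambda_{\gamma^-}$ in its chamber and makes it antidominant for $P$.
So $I(P,\gamma^-)\simeq\nabla(\gamma^-)$ by (F2).
The construction of $\gamma^+$ is symmetric.
\end{proof}

\begin{thm}\label{thm:filt}
Let $\gamma$ be a datum and put $\ell^\circ=s\cdot\{x(\gamma)\}$.
Then $\Sigma_s^*\nabla(\gamma)$ has a filtration with pieces $\nabla(\gamma_i)[-k_i]$, $k_i\ge0$, which satisfies the following conditions:
\begin{enumerate}
\item The orbit of each $x(\gamma_i)$ meets $\ell^\circ$.
\item If $\gamma$ is generic, every orbit which meets $\ell^\circ$ occurs.
The first piece belonging to that orbit has $k_i=0$ and $\gamma_i$ generic.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\alpha=\alpha_s(\gamma)$, and let $X\in\fg^\vee$ be a root vector for $\alpha^\vee$.
Choose $\mu\in X^*$ orthogonal to $\alpha$, positive on the other simple integral roots, and otherwise in general position.
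By (F2) and (F4) we may translate by a large multiple of $\mu$.
So we may assume that $|\re\langle\lambda_\gamma,\beta-\theta\beta\rangle|$ is large compared with $\langle\lambda_\gamma,\alpha\rangle$, for every root $\beta$ with $\beta-\theta\beta\notin\R\alpha$.
The signs of these numbers do not change under $s\times{}$ or Cayley transforms through $\alpha$.
Write $\nabla(\gamma)=I(P,\gamma)$.

\emph{Case 1: $\alpha$ is complex and $\theta\alpha$ is negative.}
Then $-\alpha$ is a root of $N_P$ and $I(P,s\times\gamma)=\nabla(s\times\gamma)$.
By Lemma~\ref{lem:step} there is a single piece $\nabla(s\times\gamma)$.
The element $\Ad(y)X$ is a root vector for a positive root other than $\alpha^\vee$.
Hence $X+\Ad(y)X$ commutes with $y$ and acts on the line as $X$ does.
Thus $\ell^\circ$ lies in the orbit of $x(s\times\gamma)$.

\emph{Case 2: $\alpha$ is complex and $\theta\alpha$ is positive.}
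Case 1 applies to $\gamma'=s\times\gamma$.
So the orbits meeting $\ell^\circ$ are those of $\gamma$ and $\gamma'$, and we have an exact sequence $0\to\nabla(\gamma)\to\Theta_s\nabla(\gamma)\to\nabla(\gamma')\to0$.
By Lemma~\ref{lem:BG} (1), the counit induces a map $\nabla(\gamma')\to\nabla(\gamma)$.
After applying $\psi_s$ this map is surjective, hence bijective.
Complete it to a triangle $\cF\to\nabla(\gamma')\to\nabla(\gamma)$, so that $\psi_s\cF=0$.
Applying $\Sigma_s^*$ gives a triangle $\nabla(\gamma)\to\Sigma_s^*\nabla(\gamma)\to\cF$.
The pieces are
\[
\nabla(\gamma),\quad\nabla(\gamma)[-1],\quad\nabla(\gamma').
\]

\emph{Case 3: $\alpha$ is real.}
Lemma~\ref{lem:step} gives $\Sigma_s^*\nabla(\gamma)=I(P,s\times\gamma)$.
By our choice of $\lambda_\gamma$, there is a parabolic subgroup $Q\supset P$ whose Levi factor is the group $L$ of (F3).
Induction from $Q$ takes the module $\nabla_L$ to $\nabla$ for $\gamma$, for $s\times\gamma$ and for their inverse Cayley transforms.
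We have $I(P,s\times\gamma)=\Ind_Q^G\Delta_L(s\times\gamma)$.

If the parity condition fails, this is the single piece $\nabla(s\times\gamma)$.
Here $y$ centralizes the root subgroups of $\pm\alpha^\vee$, so the whole line lies in one orbit.

If the parity condition holds, let $D$ be the direct sum of the modules $\nabla$ of the inverse Cayley transforms.
Inducing the two sequences of (F3) gives the pieces
\[
D,\quad D[-1],\quad\nabla(s\times\gamma).
\]
The cocharacter $\alpha$ of the dual torus commutes with $y$ and is transitive on $\ell^\circ\setminus\{x(s\times\gamma)\}$.
By (F4), the orbits of these pieces are therefore exactly the orbits which meet $\ell^\circ$.
Since $\psi_s\Ind_Q^GF(\gamma)=0$, we have
\begin{equation}\label{eq:D}
\dim\V D=\dim\V\nabla(\gamma).
\end{equation}
So if $\gamma$ is generic, then $D$ has a generic summand, which we put first.

\emph{Case 4: $\alpha$ is imaginary.}
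The element $X+\Ad(y)X$ commutes with $y$ and moves $x(\gamma)$ along the line.
Hence the orbit of $\gamma$ meets $\ell^\circ$.
If $\alpha$ is compact, the only piece is $\nabla(\gamma)[-1]$, and $\gamma$ is not generic by \eqref{eq:V}.

Let $\alpha$ be noncompact.
By Lemma~\ref{lem:BG} (3), $\Sigma_s^*\nabla(\gamma)$ is induced from the kernel of $\Theta_s\delta\to\delta$.
By (F3), the first piece is $\nabla(\gamma)$.
It is followed by $D[-1]$ and $\nabla(\gamma')$ for each Cayley transform $\gamma'$, where $D$ is attached to $\gamma'$ as in Case 3.
The summands of $D$ belong to the orbit of $\gamma$.
Case 3 applied to $\gamma'$ shows that the orbits meeting $\ell^\circ$ are those of $\gamma$ and of its Cayley transforms.
If $\gamma$ is generic, so is each $\gamma'$ by \eqref{eq:D}.
\end{proof}

\section{Existence of intertwining operators (regular case)}\label{sec:regular}
\begin{defn}
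Let $\cF$ be a bounded complex in degrees $\le0$ and $\cS\subset\cX_\lambda$ a union of orbits.
We say that $\cF$ is \emph{supported on} $\cS$ if $\Ext^k(\cF,\nabla(\gamma))=0$ for all $k$ whenever $x(\gamma)\notin\cS$.
We say that $\cF$ \emph{fills} $\cS$ if in addition $\Hom(\cF,\nabla(\gamma))\ne0$ for every generic $\gamma$ with $x(\gamma)\in\cS$.
\end{defn}

By (F1), $\Delta(\gamma)$ is supported on the orbit of $x(\gamma)$.
By (F5) it fills this orbit if $\gamma$ is generic.

\begin{lem}\label{lem:fill}
\begin{enumerate}
\item If $\cF$ is supported on (resp.\ fills) $\cS$, then $\Sigma_s\cF$ is supported on (resp.\ fills) $s\cdot\cS$.
\item If $\cF$ has a filtration whose pieces $\cF_i$ are supported on (resp.\ fill) $\cS_i$, then $\cF$ is supported on (resp.\ fills) $\bigcup_i\cS_i$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)
We have $\Ext^k(\Sigma_s\cF,\nabla(\gamma))=\Ext^k(\cF,\Sigma_s^*\nabla(\gamma))$, and $x(\gamma)\in s\cdot\cS$ if and only if $\ell^\circ$ meets $\cS$.
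If $\ell^\circ$ does not meet $\cS$, no piece of Theorem~\ref{thm:filt} contributes.

Suppose that $\ell^\circ$ meets $\cS$, that $\gamma$ is generic and that $\cF$ fills $\cS$.
Take the first piece whose orbit lies in $\cS$.
It is an unshifted generic $\nabla(\gamma_i)$, so $\Hom(\cF,\nabla(\gamma_i))\ne0$.
All $\Ext^k$ from $\cF$ to the earlier pieces vanish, and $\Ext^{-1}$ from $\cF$ to the later pieces vanishes for reasons of degree.
Hence this space injects into $\Hom(\cF,\Sigma_s^*\nabla(\gamma))$.

(2)
The assertion on supports is clear.
For a generic $\gamma$, take the last $i$ with $x(\gamma)\in\cS_i$.
The same reasoning shows that $\Hom(\cF_i,\nabla(\gamma))$ injects into $\Hom(\cF,\nabla(\gamma))$.
\end{proof}

\begin{thm}\label{thm:regular}
\begin{enumerate}
\item $I(P,\gamma)$ is supported on $G^\vee C^+(P,\gamma)$, and fills this set if $\gamma$ is generic.
\item If $\cF$ is supported on $\cS$ and $\cS\cap C^-(P,\gamma)=\emptyset$, then $\Ext^k(\cF,I(P,\gamma))=0$ for all $k$.
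\item If $\cF$ fills $\cS$, $\gamma$ is generic and $\cS\cap C^-(P,\gamma)\ne\emptyset$, then $\Hom(\cF,I(P,\gamma))\ne0$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows from Proposition~\ref{prop:word} and Lemma~\ref{lem:fill} (1).
For the other parts, Proposition~\ref{prop:word} gives
\[
\Ext^k(\cF,I(P,\gamma))=\Ext^k(\Sigma_{t_1}\cdots\Sigma_{t_l}\cF,\nabla(\gamma^-)).
\]
The point $x(\gamma^-)$ lies in $t_1\cdots t_l\cdot\cS$ if and only if $C^-(P,\gamma)$ meets $\cS$.
Now apply Lemma~\ref{lem:fill} (1).
\end{proof}

\section{Existence of intertwining operators (singular case)}\label{sec:singular}
By \cite{KZ} we can write $\Delta(\sigma)=\Ind_Q^L\delta_0$ and $\nabla(\sigma)=\Ind_{\overline Q}^L\delta_0$.
Here $\delta_0$ is a twist of a discrete series or a limit of discrete series of the Levi factor $M$ of $Q$.
Its parameter $(y,\lambda_0)$ is also that of $\sigma$, and $\re(\lambda_0+\Ad(y)\lambda_0)$ is dominant for $Q$.

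\begin{lem}\label{lem:stages}
The space $C^+(\delta_0)$ formed with $QN_P$ meets the same orbits as $C^+(\sigma)$.
The space $C^-(\delta_0)$ formed with $\overline QN_P$ meets the same orbits as $C^-(\sigma)$.
\end{lem}
\begin{proof}
Let $U_1$ be the centralizer of $y^2$ in $N_Q^\vee$.
Let $X\in\mathfrak u_1$ be a root vector on which $\ad\lambda_0$ is negative.
By dominance, $\ad\lambda_0$ is positive on $\Ad(y)X$.
Hence $\mathfrak u_1=\mathfrak u_1^y+(\mathfrak u_1\cap\fp(\lambda_0))$.
So $U_1^y[\lambda_0]$ is open in the affine space $U_1[\lambda_0]$.
It is also closed, being an orbit of a unipotent group.
Therefore $U^+U_1[\lambda_0]=U_1^yU^+[\lambda_0]$, which proves the first assertion.
The second is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $V$ and $V'$ have the same infinitesimal character $\lambda_0$.
Choose a positive system by ordering the roots first by the real part of their pairing with $\lambda_0$, and then by the imaginary part.
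Break the remaining ties compatibly with the chamber of $M$ which defines $\delta_0$.
Do the same for $V'$, and identify the two positive systems.
Put $\lambda=\lambda_0+\mu$ for a regular dominant $\mu\in X^*$.
By induction in stages,
\[
V=\psi I(P_1,\gamma),\qquad V'=\psi I(P_1',\gamma')
\]
for suitable data $\gamma,\gamma'$ and parabolic subgroups $P_1,P_1'$.
If $V$ and $V'$ are generic, so are $\gamma$ and $\gamma'$ by \eqref{eq:V}.

Let $p\colon\cX_\lambda\to\cX_{\lambda_0}$ be the equivariant map which sends $(y,[\lambda])$ to $(y,[\lambda_0])$.
Its fibers are flag varieties with Weyl group $W_0$.
Put $\cS=G^\vee C^+(P_1,\gamma)$.
The Bruhat decomposition of the fibers shows that $p^{-1}(p(\cS))$ is the union of the sets $s_k\cdots s_1\cdot\cS$, over reduced expressions of the elements of $W_0$.
We combine Lemma~\ref{lem:BG} (2), Lemma~\ref{lem:fill} and Theorem~\ref{thm:regular} (1).
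They show that $\cF=\psi^*\psi I(P_1,\gamma)$ is supported on $p^{-1}(p(\cS))$, and fills it if $\gamma$ is generic.

By (F4) and Lemma~\ref{lem:stages}, $p^{-1}(p(\cS))$ meets $C^-(P_1',\gamma')$ if and only if some orbit meets both $C^+(\sigma)$ and $C^-(\sigma')$.
Since $\Ext^k(V,V')=\Ext^k(\cF,I(P_1',\gamma'))$, Theorem~\ref{thm:regular} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chain}]
Let $(y,\lambda)$ and $(y',\lambda')$ be the parameters of $\chi$ and $\chi'$.
By Theorem~\ref{thm:B} we must decide when $Z(\chi,\chi')$ has a point $(g,x)$.
Write $g=\bar n\dot wn$ in the unique form given by the Bruhat decomposition, with $\bar n\in\overline N^\vee$ and $n\in N^\vee\cap\dot w^{-1}N^\vee\dot w$.
We have $g=y'gy^{-1}$.
By uniqueness, $w$ is fixed by $\Gamma$, $\bar n$ commutes with $y'$, $n$ commutes with $y$, and $\dot wy\dot w^{-1}=y'$.
So $w\in W$, and we may take $g=\dot w$.
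Then $w\chi$ has parameter $(y',w\lambda)$.

Let $B_0,\dots,B_m$ be the Borel subgroups of the connected centralizer of $y'^2$ given by the gallery from $wR^+$ to $-R^+$.
Our condition is $[\lambda']\in B_mB_0[w\lambda]$.
Since the gallery is minimal, $B_mB_0=B_mB_{m-1}\cdots B_0$.
For a weight $\nu$, a computation in $SL_2$ gives
\[
B_iB_{i-1}[\nu]=
\begin{cases}
B_i[\nu]\cup B_i[s_{\beta_i}\nu]&\text{if }\langle\nu,\beta_i^\vee\rangle\in\Z_{<0},\\
B_i[\nu]&\text{otherwise}.
\end{cases}
\]
Multiplying a character by $e^{n\beta}$ replaces its parameter $(y',\nu)$ by $(y',\nu+n\beta)$.
This gives the stated criterion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
An embedding gives a nonzero map $\Delta(V)\to\Ind_P^G\nabla(\sigma)$, and $C^+(V)$ is a point.
This proves (1).
In (2) we have $V=\Delta(V)$ and $\sigma=\nabla(\sigma)$, so Theorem~\ref{thm:B} gives the embedding.
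It is unique because $\dim\V\Ind_P^G\sigma=1$.

The condition in (3) says that $C^-(\sigma)$ meets an open orbit.
So it suffices to show that an orbit is open if and only if it carries a generic irreducible module.
The standard modules of an open orbit are irreducible \cite[Proposition~1.11]{ABV}, and one of them is generic.

Conversely, let $V$ be generic, and write $V=\Ind_Q^G\delta_0=\Ind_{\overline Q}^G\delta_0$ with parameter $(y,\lambda_0)$.
By Theorem~\ref{thm:B} (1) with $P=P'=G$, no standard module $\Delta$ of another orbit has a nonzero map to $V$.
By Theorem~\ref{thm:B} (2), the spaces $C^-(\delta_0)$ for $Q$ and for $\overline Q$ both lie in the orbit of $V$.
Hence $(\fg^\vee)^y+\fp(\lambda_0)$ contains all integral root spaces outside $\fm^\vee$.
It contains those in $\fm^\vee$ because $y$ acts by $-1$ on the roots of $\fm^\vee$.
So the orbit is open.
\end{proof}

\section{Intertwining numbers}\label{sec:numbers}
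We now prove Theorem~\ref{thm:A}.

\begin{lem}\label{lem:red2}
We may assume that the center of $G$ is an induced torus.
\end{lem}
\begin{proof}
Embed the center in an induced torus and push out.
We obtain $G\subset G_1$ with the same derived group and with Cartan subgroup $T_1\supset T$.
Extend $\chi$ to a character $\chi_1$ of $T_1$.
Then $I(\chi_1)$ restricts to $I(\chi)$, and $T_1$ acts on the right-hand side of \eqref{eq:Frob}.
A subgroup of finite index acts by scalars, so
\[
\Hom_G(I(\chi),I(\chi'))=\bigoplus_{\chi_1'}\Hom_{G_1}(I(\chi_1),I(\chi_1')),
\]
where $\chi_1'$ runs over the extensions of $\chi'$.

The map $G_1^\vee\to G^\vee$ is surjective, and its kernel is a central torus.
Let $\widetilde Z$ and $\widetilde A$ be the pullbacks of $Z(\chi,\chi')$ and $A^\vee$.
A multiple of each character of the kernel extends to $G_1^\vee$, so $\CH(\widetilde Z)=\CH(Z(\chi,\chi'))$.
The extensions $\chi_1'$ correspond to the $\widetilde A$-orbits of lifts of the parameter of $\chi'$.
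The stabilizer of a lift is $A_1^\vee=(T_1^\vee)^\Gamma$.
This group is connected, because $T_1$ is an extension of two induced tori.
Hence $\widetilde A=A_1^\vee\times A_2$ for a diagonalizable group $A_2$.
A point of $\widetilde Z$ determines such a lift, by conjugating the parameter of $\chi_1$.
Thus $\widetilde Z=\bigsqcup_{\chi_1'}A_2\times Z(\chi_1,\chi_1')$, and
\[
\CH(\widetilde Z)^{\widetilde A}=\bigoplus_{\chi_1'}\CH(Z(\chi_1,\chi_1')).\qedhere
\]
\end{proof}

With this assumption $A^\vee$ is connected.
By Steinberg's connectedness theorem, so is the centralizer $K^\vee$ of $y$ in $G^\vee$, for every $(y,[\lambda])\in\cX$.
Moreover all nondegenerate characters of $N$ are conjugate under $T$.

We may assume that $I(\chi)$ and $I(\chi')$ have the same infinitesimal character $\lambda_0$.
As in Section~\ref{sec:singular}, write them as translates of principal series with regular infinitesimal character $\lambda$.
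Proposition~\ref{prop:word} gives characters $\chi^+,\chi^-$ such that
\[
I(\chi)\simeq\psi\Sigma_{s_k}\cdots\Sigma_{s_1}I(\chi^+),\qquad
I(\chi')\simeq\psi\Sigma^*_{t_l}\cdots\Sigma^*_{t_1}I(\chi^-).
\]
Here $I(\chi^+)=\Delta(\chi^+)$ and $I(\chi^-)=\nabla(\chi^-)$.
We take $\lambda=d\chi^+$ and write $x(\chi^+)=(y,[\lambda])$.
Put
\[
\Theta=\Theta_{t_1}\cdots\Theta_{t_l}\,\psi^*\psi\,\Theta_{s_k}\cdots\Theta_{s_1}.
\]
For $1\le i\le k+l$, let $\Theta^{(i)}$ be obtained by omitting the $i$-th of the factors $\Theta_{s_j},\Theta_{t_j}$.
By adjunction,
\begin{equation}\label{eq:coker}
\Hom(I(\chi),I(\chi'))=\Hom\Bigl(\Coker\bigl({\textstyle\bigoplus_i}\Theta^{(i)}I(\chi^+)\to\Theta I(\chi^+)\bigr),I(\chi^-)\Bigr).
\end{equation}

Let $\fa^*\subset\fh^*$ be the Lie algebra of $A^\vee$.
Put $S_\fa=\C[[\fa^*]]$, a quotient of $S$.
Let $\mathsf B$ be the result of applying to $S_\fa$ the functors $S\otimes_{S^s}-$ and $S\otimes_{S^{W_0}}-$ which correspond to the factors of $\Theta$.
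It is an $(S,S_\fa)$-bimodule, free of finite rank over $S_\fa$.
Over the fraction field of $S_\fa$ it is a direct sum of components indexed by $w\in W(\lambda)$, on which $S$ acts through $w^{-1}\colon\fa^*\to\fh^*$.
These maps are distinct because $\fa^*$ contains regular elements.
Set
\[
\Omega=\{w\in W(\lambda)\mid(y,[w\lambda])\in G^\vee x(\chi^-)\}.
\]
Let $\mathsf B_\Omega\subset\mathsf B$ consist of the elements whose components outside $\Omega$ vanish.
Define $\mathsf B^{(i)}_\Omega$ from $\Theta^{(i)}$ in the same way.
The maps $S\to S\otimes_{S^s}S$, $1\mapsto\alpha^\vee\otimes1+1\otimes\alpha^\vee$, give a finite-dimensional space
\[
\mathsf H=\C\otimes_S\Coker\bigl({\textstyle\bigoplus_i}\mathsf B_\Omega^{(i)}\to\mathsf B_\Omega\bigr)\otimes_{S_\fa}\C.
\]
Theorem~\ref{thm:A} follows from the next two propositions.

\begin{prop}\label{prop:rep}
We have $\Hom(I(\chi),I(\chi'))\simeq\mathsf H^*$.
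\end{prop}
\begin{proof}
For a module $V$ with generalized infinitesimal character $\lambda$, let $E(V)$ be the generalized $\chi^-e^\rho$-eigenspace of $T$ on $J(V)$.
The functor $E$ is exact, since $J$ is.
The weight $d\chi^-$ is negative on all integral roots in $R^+$.
Hence $d\chi^-+\rho$ is not a weight of $\fn J(V)$, and $E(V)$ is also the generalized eigenspace in $J(V)/\fn J(V)$.
Since $\lambda$ is regular, $\fh$ acts on $E(V)$ through $S$.
So \eqref{eq:Frob} becomes
\begin{equation}\label{eq:E}
\Hom(V,I(\chi^-))=(\C\otimes_SE(V))^*.
\end{equation}
In particular $\dim E(V)$ is the multiplicity in $V$ of the Langlands submodule $\pi$ of $I(\chi^-)$.

We construct a natural map $E\to\V$.
For an $S_\fa$-module $F$ of finite length, regarded as a representation of the split component of $T$, write $I(\xi\otimes F)$ for the module induced from a character $\xi$ twisted by $F$.
An exact $S_\fa$-linear functor of $F$ with finite-dimensional values is the tensor product with a free module of finite rank.
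In particular $\V I(\xi\otimes F)\simeq F$.

Let $\xi$ be the conjugate of $\chi^-$ by the longest element of $W$, so that $I(\xi)=\Delta(\pi)$.
Let $\mathfrak i$ be the maximal ideal of $S_\fa$ and put
\[
E'(V)=\varinjlim_n\Hom\bigl(I(\xi\otimes S_\fa/\mathfrak i^n),V\bigr).
\]
Taking contragredients and applying the first paragraph to $\xi^{-1}$, we see that $E'$ is exact and that $\dim E'(V)=[V:\pi]$.
Thus $E$ and $E'$ are both pro-represented by the projective cover of $\pi$, and $E\simeq E'$.
Now $\varprojlim_n\V I(\xi\otimes S_\fa/\mathfrak i^n)=S_\fa$ is a cyclic $S$-module.
Evaluation on a generator defines the map $E\to\V$.
It is injective on every module all of whose irreducible submodules are generic.

The module $\Theta I(\chi^+)$ has this property.
Indeed, by Lemma~\ref{lem:step}, $I(\chi^+)$ embeds in a module $\psi_s^*V_0$ for each $s$.
So no $\psi_s$ kills an irreducible submodule of $I(\chi^+)$, and these submodules are generic by (F5).
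If $V\subset\Theta I(\chi^+)$ is irreducible and $\Theta^*$ is the adjoint of $\Theta$, there is a nonzero map $\Theta^*V\to I(\chi^+)$.
Hence $\V\Theta^*V\ne0$, and $\V V\ne0$ by \eqref{eq:V}.

Write $E(\Theta I(\chi^+\otimes F))=\mathsf E\otimes_{S_\fa}F$ with $\mathsf E$ free.
By \eqref{eq:V} we have $\V\Theta I(\chi^+\otimes F)=\mathsf B\otimes_{S_\fa}F$.
We obtain a bimodule map $\mathsf E\to\mathsf B$ which is injective modulo $\mathfrak i$.
Thus $\mathsf E$ is a direct summand of $\mathsf B$ as an $S_\fa$-module.

To identify it, filter $\Theta I(\chi^+\otimes F)$ as at the beginning of Section~\ref{sec:filt}.
The pieces are modules $I(\chi^+e^{w\lambda-\lambda}\otimes F)$ with $w\in W(\lambda)$, and $S$ acts on such a piece through $w^{-1}$.
Each piece contributes rank one to $\mathsf B$.
Its contribution to $\mathsf E$ has rank $[I(\chi^+e^{w\lambda-\lambda}):\pi]$.
To compute this number, replace the principal series by the standard module $\Delta$ with the same composition factors, and use \eqref{eq:E} and (F1).
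The number is one if $\chi^+e^{w\lambda-\lambda}$ is $W$-conjugate to $\chi^-$, and zero otherwise.
This character has parameter $(y,w\lambda)$, so the condition means $w\in\Omega$.

Hence $\mathsf E$ and $\mathsf B_\Omega$ agree over the fraction field.
Both have torsion-free cokernel in $\mathsf B$, so $\mathsf E=\mathsf B_\Omega$.
The same holds for each $\Theta^{(i)}$, compatibly with the adjunction maps.
Now apply \eqref{eq:E} to \eqref{eq:coker}.
\end{proof}

\begin{prop}\label{prop:geom}
We have $\CH(Z(\chi,\chi'))\simeq\mathsf H$.
\end{prop}
\begin{proof}
Let $\cB\subset\cX_\lambda$ be the flag variety of $\fg(\lambda)$ through $x(\chi^+)$.
Let $Y$ be the Bott--Samelson variety of galleries which start at $x(\chi^+)$ and have type
\[
s_1,\dots,s_k,\ W_0,\ t_l,\dots,t_1.
\]
Thus consecutive points lie on a line of the given type, or on a fiber of $p\colon\cX_\lambda\to\cX_{\lambda_0}$.
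Let $f\colon Y\to\cB$ be the end point.
Let $Y^{(i)}$ be the divisor on which the step omitted in $\Theta^{(i)}$ is stationary, and let $Y^\circ$ be the complement of these divisors.
The completed $A^\vee$-equivariant cohomology of $Y$ is $\mathsf B$, where $S$ acts by Chern classes from $\cB$.
The Gysin map of $Y^{(i)}\subset Y$ is, up to sign, the map used to define $\mathsf H$.

Put $O=\cB\cap G^\vee x(\chi^-)$.
If $O$ is empty, both sides are zero.
Otherwise $O$ is a $K^\vee$-orbit of $y$-stable Borel subalgebras, so it is a flag variety of $K^\vee$.
The Borel subalgebra $\fp(\lambda)$ is $y$-stable, and $A^\vee$ is a maximal torus of $K^\vee$.
The resulting Bruhat cells $O_v$ of $O$ are indexed by its $A^\vee$-fixed points, that is, by $v\in\Omega$.
Each lies in a Schubert cell of $\cB$, so $f^{-1}(O_v)\simeq O_v\times f^{-1}(v)$.
The fibers of a Bott--Samelson map are paved by affine spaces.
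Hence so is $f^{-1}(O)$.
Its homology is even and equals its Chow group, and its equivariant homology is free.

We claim that $H^*(Y)\to H^*(f^{-1}(O))$ is surjective; the argument is modeled on \cite{Gi}.
First, $H^*(\cB)\to H^*(O)$ is surjective, since $H^*(O)$ is generated by Chern classes.
Second, $H^*(Y)\to H^*(f^{-1}(v))$ is surjective.
Indeed, a cocharacter of the dual torus contracts an open neighborhood of $v$ to $v$.
The preimage of this neighborhood has the same cohomology as $f^{-1}(v)$.
This cohomology is pure, so it comes from the smooth compactification $Y$.

Now add the cells $O_v$ one at a time, so that their union $O'$ stays closed.
Adding $O_v$ enlarges $H^*(f^{-1}(O'))$ by the subspace $H_c^{\mathrm{top}}(O_v)\otimes H^*(f^{-1}(v))$.
An element of this subspace is the product of the class of $H_c^{\mathrm{top}}(O_v)\subset H^*(O')$, which comes from $\cB$, with a class from $Y$.
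The claim follows by induction.

By the claim, the completed equivariant homology of $f^{-1}(O)$ is a direct summand of $\mathsf B$ over $S_\fa$.
By the localization theorem it agrees with $\mathsf B_\Omega$ over the fraction field.
Hence it equals $\mathsf B_\Omega$.
The same applies to each $Y^{(i)}$.
The excision sequence for Chow groups gives
\begin{equation}\label{eq:CH}
\CH(Y^\circ\cap f^{-1}(O))=\Coker\bigl({\textstyle\bigoplus_i}\mathsf B_\Omega^{(i)}\to\mathsf B_\Omega\bigr)\otimes_{S_\fa}\C.
\end{equation}

Consider
\[
Z'=\{(g,q)\in G^\vee\times Y^\circ\mid gf(q)=x(\chi^-)\}.
\]
This is a principal bundle over $Y^\circ\cap f^{-1}(O)$ for the stabilizer of $x(\chi^-)$, a connected solvable group.
So $\CH(Z')$ is the quotient of \eqref{eq:CH} by the action of the first Chern classes of the associated line bundles.
These line bundles are exactly the restrictions of the homogeneous line bundles on $\cB$.
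Hence $\CH(Z')=\mathsf H$.

It remains to compare $Z'$ with $Z(\chi,\chi')$.
Let $\widetilde C^+$ and $\widetilde C^-$ be the affine spaces of the two regular principal series which translate to $I(\chi)$ and $I(\chi')$.
They are Schubert cells, of dimensions $k$ and $l$ by the proof of Proposition~\ref{prop:word}.
So the two words are reduced, and galleries of these types without stationary steps are determined by their end points.
Therefore
\[
Z'\simeq\{(g,x,x')\in G^\vee\times\widetilde C^+\times\widetilde C^-\mid p(gx)=p(x')\}.
\]
The maps $p\colon\widetilde C^+\to C^+(\chi)$ and $p\colon\widetilde C^-\to C^-(\chi')$ are trivial bundles of affine spaces.
So is $Z'\to Z(\chi,\chi')$, and the two varieties have the same Chow group.
\end{proof}

\end{document}
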